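\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Mbar}{\overline{M}_{0,n}}
\newcommand{\dsep}{\delta_{\mathrm{sep}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Optimal Arakelov and Szpiro inequalities for hyperelliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the best constants in the inequalities of Arakelov and Szpiro for
semistable families of complex hyperelliptic curves of genus $g\geq 2$. They are
$(g+1)/4$ and $2g+3+1/g$.
\end{abstract}

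\maketitle

\section{Introduction}

This paper determines how large the invariants of a family of hyperelliptic
curves can be, given the genus of the base and the number of singular fibres
(Theorems \ref{main} and \ref{sharp}). As an application we obtain the optimal
form of the Szpiro inequality of Bogomolov, Katzarkov and Pantev for
hyperelliptic Lefschetz fibrations (Theorem \ref{lefschetz}).

Let $f:X\to B$ be a non-isotrivial semistable fibration of genus $g$ over a
complex projective curve of genus $b$, with $s$ singular fibres. Write
$\lambda=\deg f_*\omega_{X/B}$, and let $\delta$ be the number of nodes in the
fibres. Two basic inequalities are
\begin{equation}\label{classical}
\lambda\leq \frac g2\,(2b-2+s),\qquad \delta\leq(4g+2)(2b-2+s).
\end{equation}
The first is the Arakelov inequality \cite{ar,fa}. The second is due to Szpiro
for $g=1$ and to Beauville \cite{be} in general; a slightly weaker version for
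hyperelliptic fibrations over $\PP^1$ had been proved topologically in
\cite{bkp}. Both are attained in genus one. For $g\geq2$ both are strict, by work
of Tan \cite{tan}, Liu \cite{liu} and Beauville. Further strict Arakelov
inequalities are found in \cite{vz,lz}. These results leave open what the best
constants are, and to our knowledge this was not known in any genus $g\geq2$.

We solve the problem for hyperelliptic fibrations, and hence for all fibrations
of genus two. The answer is
\[
\lambda\leq \frac{g+1}{4}\,(2b-2+s),\qquad
\delta\leq\Bigl(2g+3+\frac1g\Bigr)(2b-2+s),
\]
and for each $g$ a single family over $\PP^1$ attains both bounds. So for large
$g$ the constants in \eqref{classical} are about twice too big. In genus two,
$1$ and $10$ get replaced by $3/4$ and $15/2$. We do not treat non-hyperelliptic
fibrations.

The proof has two steps. First we express Mumford's isomorphism through the
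Weierstrass sections. This writes $\lambda$ in terms of the degrees of the $2g+2$
cotangent lines at the branch points. Next we bound each of these degrees by
$2b-2+s$, applying the argument of Milnor \cite{mi} and Wood \cite{wo} to
Nielsen's action on a circle at infinity. For a surface bundle with a section,
the bound $2b-2$ on the self-intersection of the section is known, see Morita
\cite{mo} and Baykur, Korkmaz and Monden \cite{bkm}. What we need in addition is
that a singular fibre costs at most $1$, however many nodes it has.

\section{Stable pointed rational curves}

We work over $\C$. Let $n\geq4$, and let $\Mbar$ be the moduli space of stable
curves of genus zero with marked points $p_1,\ldots,p_n$. It is a smooth
projective variety \cite{kn}. Its boundary has one irreducible component
$D_{I|J}$ for each unordered partition $\{1,\ldots,n\}=I\sqcup J$ with
$\#I,\#J\geq2$. For $2\leq k\leq n/2$ let $\Delta_k$ be the sum of the components
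for which one of the two parts has $k$ elements. Let $\psi_i$ be the first Chern
class of the cotangent line at $p_i$. The following relation is well known.

\begin{proposition}\label{keel}
In $H^2(\Mbar,\Q)$ we have
\[ \sum_{i=1}^n\psi_i=\sum_{2\leq k\leq n/2}\frac{k(n-k)}{n-1}\,\Delta_k . \]
Each coefficient on the right is at least $2(n-2)/(n-1)$.
\end{proposition}

\begin{proof}
For distinct indices $i,j,l$, the class $\psi_i$ is the sum of the $D_{I|J}$ with
$i\in I$ and $j,l\in J$; see \cite{acg}, Chapter XVII. Add these relations over
all ordered triples. Each $\psi_i$ then occurs $(n-1)(n-2)$ times. A component of
$\Delta_k$ occurs
\[ k(n-k)(n-k-1)+(n-k)k(k-1)=k(n-k)(n-2) \]
times.
\end{proof}

\section{Mumford's isomorphism and the Weierstrass sections}\label{weier}

In this section we compute the invariants of a hyperelliptic fibration on
$\Mbar$. A semistable fibration $f:X\to B$ is a morphism from a smooth projective
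surface onto a smooth connected projective curve, whose fibres are connected,
reduced and nodal, and contain no $(-1)$-curves. We assume that the general fibre
is hyperelliptic of genus $g\geq2$. Let $S\subset B$ be the set of critical
values, and put
\[ n=2g+2,\qquad s=\#S,\qquad e=2b-2+s . \]
Let $\dsep$ be the number of nodes that disconnect their fibre. Taking degrees in
Mumford's isomorphism \cite{mu} gives
\begin{equation}\label{mumford}
12\lambda=\omega_{X/B}^2+\delta .
\end{equation}

The Weierstrass points form an \'etale cover of $B\setminus S$ of degree $n$. It
splits over a connected cover $B'\to B$, of degree $d$ say, which is unramified
outside $S$. Replace $X$ by the minimal resolution of $X\times_BB'$. This
multiplies $\lambda$, $\delta$ and $\dsep$ by $d$. It also multiplies $e$ by $d$,
since $-e$ is the Euler characteristic of $B\setminus S$. For our inequalities we
may therefore assume that the Weierstrass points are given by sections
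$W_1,\ldots,W_n$, and we do so for the rest of this section.

Their images in the quotient by the hyperelliptic involution $\sigma$ define a
morphism $B\setminus S\to M_{0,n}$. It extends to $u:B\to\Mbar$. We put
\[ \psi=\sum_i\deg u^*\psi_i,\qquad \Delta=\sum_k\deg u^*\Delta_k . \]

\begin{proposition}\label{identity}
We have $\delta=2\Delta-3\dsep$ and $\psi=8\lambda+2\dsep$.
\end{proposition}

Together with Proposition \ref{keel}, the second formula is a form of the
relation of Cornalba and Harris \cite{ch}. We derive it by evaluating
$\omega_{X/B}^2$ on the Weierstrass sections, as de Jong \cite{dj} does for smooth
families at the level of Deligne pairings.

Let $Z\to B$ be the stable model of the general fibre marked by
$W_1,\ldots,W_n$. It exists over $B$ because $f$ is semistable \cite{kn}. By
uniqueness of stable models, $\sigma$ extends to $Z$. Let
$h:Z\to Y=Z/\langle\sigma\rangle$ be the quotient map, and let $P_i=h(W_i)$. A
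node has \emph{thickness} $m$ if its local equation is $vw=t^m$, where $t$ is a
local coordinate on $B$.

\begin{lemma}\label{model}
The following hold.
\begin{itemize}
\item[(i)] The minimal resolution of $Z$ is $X$.
\item[(ii)] The family $(Y;P_1,\ldots,P_n)$ is the stable family classified by
$u$, and $\omega_{Z/B}=h^*(\omega_{Y/B}+\frac12\sum P_i)$ as $\Q$-divisor classes.
\item[(iii)] Above a node of $Y/B$ of thickness $m$ there lie either two
non-separating nodes of thickness $m$, or one separating node of thickness $m/2$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider a fixed point of $\sigma$ at which $Z/B$ is smooth. Since $\sigma$ is
not the identity, in suitable coordinates it acts there by $(t,z)\mapsto(t,-z)$.
So the point lies on some $W_i$. In particular $\sigma$ fixes no component of a
fibre pointwise.

Suppose that a smooth rational component met the rest of its fibre in only one
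point. By stability it would carry two marked points. Then $\sigma$ would preserve
it and fix three of its points, hence all of them. This is impossible. So the
minimal resolution of $Z$ has no $(-1)$-curves in its fibres, which proves (i).

At a fixed node $vw=t^m$ the involution can be written as $(v,w)\mapsto(w,v)$ or
as $(v,w)\mapsto(-v,-w)$. In the first case a horizontal curve of fixed points
would pass through the node. But the $W_i$ avoid the nodes, so only the second
case occurs. The quotient is then a node of thickness $2m$. A pair of nodes
exchanged by $\sigma$ gives a node of the same thickness.

Thus $Y/B$ is a nodal family of genus zero, and the $P_i$ are disjoint sections
in its smooth locus. We have $h^*P_i=2W_i$ and
$\omega_{Z/B}=h^*\omega_{Y/B}+\sum W_i$. Hence $\omega_{Y/B}+\sum P_i$ pulls back
to the relatively ample class $\omega_{Z/B}+\sum W_i$, and (ii) follows.

Finally, a node of a fibre of $Y$ divides that fibre into two connected
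subcurves. Each contains a marked point, so each has connected preimage in $Z$.
The two preimages meet in one node or in two. In the first case that node is
separating, and in the second case neither is. This completes (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{identity}]
Let $d_0$ and $d_1$ be the total thicknesses of the nodes of $Y/B$ with two
preimages and with one preimage, respectively. A node of thickness $m$ gives $m$
nodes on the minimal resolution. So Lemma \ref{model} yields
\[ \Delta=d_0+d_1,\qquad \delta=2d_0+\tfrac12d_1,\qquad \dsep=\tfrac12d_1 . \]
This proves the first formula.

The minimal resolutions of $Y$ and $Z$ are crepant. That of $Y$ is a
$\PP^1$-bundle over $B$ blown up $\Delta$ times, so $\omega_{Y/B}^2=-\Delta$. By
adjunction, $\omega_{Y/B}\cdot P_i=-P_i^2=\deg u^*\psi_i$. Therefore
\[ \omega_{X/B}^2=2\Bigl(\omega_{Y/B}+\tfrac12\sum P_i\Bigr)^2
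=-2\Delta+\tfrac32\psi . \]
Now \eqref{mumford} and the first formula give $12\lambda=\frac32\psi-3\dsep$,
which is the second formula.
\end{proof}

\section{Flat circle bundles}\label{flat}

In this section and the next, $B$ is any closed connected oriented surface of
genus $b$, and $S\subset B$ is a set of $s$ points with $e=2b-2+s>0$. A
\emph{flat structure} on an oriented circle bundle is a system of local
trivialisations whose transition functions are locally constant, with values in
$\mathrm{Homeo}^+(S^1)$. A section is \emph{flat} if it is locally constant in
these trivialisations. We need the following version of the Milnor--Wood
inequality \cite{mi,wo}. Since the exact constant matters, we include the proof.

\begin{proposition}\label{mw}
Let $C\to B$ be an oriented circle bundle with a flat structure over
$B\setminus S$. Suppose that the points of $S$ are the centres of disjoint closed
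discs $D_1,\ldots,D_s$, and that over each $\partial D_j$ there is a flat section
which extends to a continuous section over $D_j$. Then the Euler number of $C$
has absolute value at most $e$.
\end{proposition}

Let $G$ be the group of increasing homeomorphisms of $\R$ that commute with
$T:x\mapsto x+1$.

\begin{lemma}\label{move}
Let $\alpha,\beta\in G$.
\begin{itemize}
\item[(i)] If $\alpha(x_0)\leq x_0+k$ for some $x_0\in\R$ and $k\in\Z$, then
$\alpha(x)<x+k+1$ for all $x$.
\item[(ii)] The commutator $[\alpha,\beta]=\alpha\beta\alpha^{-1}\beta^{-1}$
satisfies $[\alpha,\beta](x)<x+1$ for some $x$, and $[\alpha,\beta](x)<x+2$ for
all $x$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i) we may assume that $x_0-1<x\leq x_0$. Then
$\alpha(x)\leq x_0+k<x+k+1$.

For (ii), note that the commutator does not change when $\alpha$ is multiplied by
a power of $T$. Take the largest power for which $\alpha(x)<x+1$ holds for all
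$x$. By maximality, $\alpha(x_0)\geq x_0$ for some $x_0$. At $x=\beta(x_0)$ we
then have $\beta\alpha^{-1}\beta^{-1}(x)\leq x$, so
$[\alpha,\beta](x)\leq\alpha(x)<x+1$. The last assertion follows from (i).
\end{proof}

\begin{proof}[Proof of Proposition \ref{mw}]
Choose standard generators of $\pi_1(B\setminus S)$. Lift the holonomies of the
$2b$ handle generators arbitrarily to elements $\alpha_i,\beta_i\in G$. The
holonomy around $\partial D_j$ has a preferred lift $\gamma_j\in G$, obtained by
following parallel transport in a trivialisation of $C$ over $D_j$. In this
trivialisation the given flat section has winding number zero. So $\gamma_j$ has
a fixed point. The description of the Euler number as the obstruction to a
section gives
\[ [\alpha_1,\beta_1]\cdots[\alpha_b,\beta_b]\,\gamma_1\cdots\gamma_s=T^d, \]
where $d$ is the Euler number up to sign.

By Lemma \ref{move}, each commutator increases every real number by less than
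$2$, and each $\gamma_j$ increases it by less than $1$. Start at a point where
the rightmost factor does better: a fixed point if that factor is $\gamma_s$, and
a point as in Lemma \ref{move}(ii) otherwise. There are at least two factors,
because $e>0$. We obtain the strict inequality $d<2b+s-1$, so $d\leq e$.
Conjugating the relation by $x\mapsto-x$ gives $-d\leq e$ as well.
\end{proof}

\section{The degree of a cotangent line}

Here we apply Proposition \ref{mw} to the tangent directions at a marked point.
The result is topological.

\begin{proposition}\label{psi}
Let $u:B\to\Mbar$ be a continuous map with $u(B\setminus S)\subset M_{0,n}$. Then
$|\deg u^*\psi_i|\leq 2b-2+s$ for every $i$.
\end{proposition}

For holomorphic $u$ this is a height inequality. Related bounds with a factor
$1+\varepsilon$ were conjectured by Vojta and proved by Yamanoi \cite{ya} and
McQuillan; see \cite{lzz} for a recent proof by curvature methods. We need the
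bound exactly as stated, with no error term.

By symmetry we take $i=1$. Let $C\to\Mbar$ be the circle bundle of tangent rays
at $p_1$. Its Euler class is $-\psi_1$. For $y\in M_{0,n}$ consider the surface
\[ \Sigma_y=\PP^1\setminus\{p_2,\ldots,p_n\}, \]
with $p_1$ as base point. As $n\geq4$, it is hyperbolic of finite area. Let
$\pi_y:(\D,0)\to(\Sigma_y,p_1)$ be a holomorphic universal covering by the unit
disc. Geodesic rays from $0$ identify the fibre $C_y$ with $\partial\D$. A
non-trivial element $\gamma\in\pi_1(\Sigma_y,p_1)$ acts on $\D$ as a hyperbolic
or parabolic transformation. So it defines a point
\[ \xi(\gamma)=\lim_{k\to+\infty}\gamma^k(0)\in C_y , \]
which does not depend on the choice of $\pi_y$. Since $\Sigma_y$ has finite area,
these points are dense in $C_y$. The next lemma is Nielsen's classical
construction; compare \cite{mo}.

\begin{lemma}\label{nielsen}
Over $M_{0,n}$ the bundle $C$ has a flat structure with the following property.
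If $\gamma_y\in\pi_1(\Sigma_y,p_1)$ is a locally constant family of non-trivial
elements over an open set, then $y\mapsto\xi(\gamma_y)$ is a flat section.
\end{lemma}

\begin{proof}
Near $y_0\in M_{0,n}$ choose diffeomorphisms $\phi_y$ of the sphere that carry
the marked points of $y_0$ to those of $y$, depend smoothly on $y$, and satisfy
$\phi_{y_0}=\mathrm{id}$. They are quasiconformal, and their Beltrami
coefficients vary continuously in the supremum norm. Normalise $\pi_y$ by a local
section of $C$, and lift $\phi_y:\Sigma_{y_0}\to\Sigma_y$ to a map
$\tilde\phi_y:\D\to\D$ fixing $0$.

A quasiconformal homeomorphism of $\D$ extends to the closed disc, and by
\cite{ab} the extension of $\tilde\phi_y$ depends continuously on $y$. In
particular $\pi_y$ and the deck transformations vary continuously. The boundary
values of $\tilde\phi_y$ trivialise $C$ near $y_0$. They conjugate the actions of
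the fundamental groups, so they send $\xi(\gamma_{y_0})$ to $\xi(\gamma_y)$.

On a small ball in the overlap of two such trivialisations, the transition
function is therefore independent of $y$ on a dense subset of the circle. By
continuity it is independent of $y$ on the whole circle.
\end{proof}

\begin{lemma}\label{boundary}
Every $y_0\in\Mbar$ has an open neighbourhood $U$ with a section $\eta$ of $C$,
such that over $U\cap M_{0,n}$ the section $\eta$ is homotopic to a flat section.
\end{lemma}

\begin{proof}
In the stable curve $y_0$, the component containing $p_1$ has at least two other
special points. Choose marked points $p_j$ and $p_l$ that lie at, or on the
branches attached at, two different ones. Every stable curve has a unique map $z$
to $\PP^1$ which is an isomorphism on one component, is constant on the others,
and satisfies
\[ z(p_1)=1,\qquad z(p_j)=0,\qquad z(p_l)=\infty . \]
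These maps form a morphism on the universal curve. On the curve $y_0$ we have
$z(p_k)\neq1$ for all $k\neq1$.

Choose a smooth embedded loop $\ell:\R/\Z\to\C^*$ with $\ell(0)=1$, which winds
once around $0$ and avoids the values $z(p_k)$, $k\neq1$, taken at $y_0$. Let $U$
be the open set of all $y$ for which $\ell$ avoids the values $z(p_k)$, $k\neq1$.
For $y\in U$ the component through $p_1$ is not contracted by $z$, for otherwise
a second marked point would map to $1$. So $\ell'(0)$ defines a section $\eta$ of
$C$ over $U$.

For $y\in U\cap M_{0,n}$ the coordinate $z$ identifies $\Sigma_y$ with a subset
of $\C^*$ containing $\ell$. Thus $\ell$ defines a locally constant family
$\gamma_y\in\pi_1(\Sigma_y,p_1)$. These elements have infinite order, because
their image in $\pi_1(\C^*)$ does. By Lemma \ref{nielsen} the section
$\xi(\gamma_y)$ is flat.

Let $\tilde\ell_y:[0,\infty)\to\D$ be the lift, starting at $0$, of the path that
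runs repeatedly around $\ell$. It never returns to $0$. Indeed, $\ell$ passes
through $p_1$ only at integer times, and $\gamma_y^k(0)\neq0$ for $k>0$. Hence
\[ H_t(y)=\tilde\ell_y(t)/|\tilde\ell_y(t)|\in\partial\D=C_y,\qquad 0<t<\infty, \]
is a continuous family of sections over $U\cap M_{0,n}$.

As $t\to0$, the section $H_t$ tends to $\eta$, locally uniformly in $y$. For
large $t$ we use the relation $\tilde\ell_y(t+k)=\gamma_y^k\tilde\ell_y(t)$.
Locally in $y$ the transformations $\gamma_y$ are all parabolic or all
hyperbolic, according as $\ell$ is peripheral or not. So they can be conjugated,
continuously in $y$, to $w\mapsto w\pm1$ or to $w\mapsto r(y)w$ with $r(y)>1$ on
the upper half plane. It follows that $H_t(y)\to\xi(\gamma_y)$ as $t\to\infty$,
again locally uniformly. Thus $H_t$, for $0\leq t\leq\infty$, is the required
homotopy.
\end{proof}

\begin{proof}[Proof of Proposition \ref{psi}]
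By Lemma \ref{nielsen}, the bundle $u^*C$ is flat over $B\setminus S$. Around the
points of $S$ choose disjoint discs $D_j$, each mapped by $u$ into a set $U$ as
in Lemma \ref{boundary}. That lemma provides a flat section over $\partial D_j$
which is homotopic to the restriction of a section over $D_j$. Such a section
itself extends over $D_j$. Now apply Proposition \ref{mw}.
\end{proof}

\section{The Arakelov and Szpiro inequalities}

We return to the fibrations of Section \ref{weier}. Recall that $2b-2+s$ is
positive for a non-isotrivial semistable fibration \cite{ar}. We can now prove
our main result.

\begin{theorem}\label{main}
Let $f:X\to B$ be a non-isotrivial semistable fibration whose general fibre is
hyperelliptic of genus $g\geq2$. Let $b$ be the genus of $B$, and let $s$ be the
number of singular fibres. Then
\begin{align}
\deg f_*\omega_{X/B}+\frac{\dsep}{4}&\leq\frac{g+1}{4}\,(2b-2+s),
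\label{arakelov}\\
\delta+3\dsep&\leq\frac{(g+1)(2g+1)}{g}\,(2b-2+s).\label{szpiro}
\end{align}
Equality in \eqref{szpiro} implies equality in \eqref{arakelov}.
\end{theorem}

\begin{proof}
As explained in Section \ref{weier}, we may assume that the Weierstrass points
are sections. Proposition \ref{psi} then gives $\psi\leq ne$, with $n=2g+2$. By
Proposition \ref{identity} this says that $8\lambda+2\dsep\leq(2g+2)e$, which is
\eqref{arakelov}.

The map $u$ is holomorphic and its image is not contained in the boundary. So all
the numbers $\deg u^*\Delta_k$ are non-negative. Propositions \ref{identity} and
\ref{keel} now give
\[ \delta+3\dsep=2\Delta\leq\frac{n-1}{n-2}\,\psi\leq\frac{n(n-1)}{n-2}\,e , \]
which is \eqref{szpiro}. Equality here forces $\psi=ne$, and this is equality in
\eqref{arakelov}.
\end{proof}

\begin{remark}
The arXiv version of \cite{be} ends with an example having $g=3$, $b=0$ and
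$s=5$, for which it records $\delta=40$. Our bound for these values is $28$. The
count $40$ is a slip, as it already conflicts with the two inequalities used in
that note. Xiao's slope inequality would give $\omega_{X/B}^2\geq80/7>11$, while
Tan's strict canonical class inequality gives $\omega_{X/B}^2<12$.
\end{remark}

\section{An extremal family}

In this section we show that neither constant can be lowered. The family that we
use comes from Veech's regular polygons \cite{ve}; equations of this shape are
given by Lochak \cite{lo}. We compute its invariants directly.

\begin{theorem}\label{sharp}
For every $g\geq2$ there is a non-isotrivial semistable hyperelliptic fibration
of genus $g$ over $\PP^1$ with
\[ s=2g+2,\qquad \lambda=\frac{g(g+1)}2,\qquad \delta=(2g+2)(2g+1),\qquad
\dsep=0 . \]
It attains equality in both \eqref{arakelov} and \eqref{szpiro}.
\end{theorem}

\begin{proof}
Let $n=2g+2$, and let $\zeta$ be a primitive $n$-th root of unity. In the plane
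with coordinates $(x:t_0:t_1)$ consider the lines
\[ L_k:\quad x=\zeta^kt_0+\zeta^{-k}t_1,\qquad k\in\Z/n\Z . \]
They are distinct tangents of the conic $x^2=4t_0t_1$, so no three are
concurrent. None passes through $O=(1:0:0)$. Blow up $O$, and take the double
cover branched along the $n$ lines. Projection from $O$ makes this surface a
family of hyperelliptic curves of genus $g$ over $\PP^1$, with affine equation
\[ y^2=\prod_{k\in\Z/n\Z}(x-\zeta^k-\zeta^{-k}t),\qquad t=t_1/t_0 . \]

For $j\neq k$ the lines $L_j$ and $L_k$ meet above $t=\zeta^{j+k}$. So the
singular fibres lie above the $n$ points $t=\zeta^m$. For even $m$ the fibre is
irreducible with $g$ nodes. For odd $m$ it consists of two smooth rational curves
meeting in $g+1$ nodes. All fibres are thus stable, no node is separating, and
the family is not isotrivial.

At each of the $\binom n2$ intersection points, the two lines are transverse to
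each other and to the fibre. The corresponding node therefore has thickness $2$.
So the minimal resolution is a semistable fibration with $s=n$ and
$\delta=n(n-1)$. Since $e=n-2=2g$, equality holds in \eqref{szpiro}. By Theorem
\ref{main} it also holds in \eqref{arakelov}, which gives the value of $\lambda$.
\end{proof}

\begin{remark}
Many other families attain the bound for $\lambda$. On a Teichm\"uller curve in
the hyperelliptic component of the stratum $\mathcal H(g-1,g-1)$, the sum of the
Lyapunov exponents is $(g+1)/2$, see \cite{cm,ekz}. For a semistable family over
a finite unramified cover of such a curve, this sum equals $2\lambda/e$. These
curves are dense in the hyperelliptic locus. So the constant $(g+1)/4$ cannot be
improved by excluding the families that lie in a proper closed subset of that
locus.
\end{remark}

\section{Hyperelliptic Lefschetz fibrations}

Proposition \ref{psi} does not need a holomorphic map, and we end by using this
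freedom. Let $\iota$ be a hyperelliptic involution of a closed oriented surface
of genus $g\geq2$, and let $H_g$ be its centraliser in the mapping class group.
By a \emph{positive multitwist of length $N$} we mean a product of $N$ right Dehn
twists about pairwise disjoint, homotopically non-trivial simple closed curves.
Parallel curves are allowed.

Consider a relatively minimal hyperelliptic Lefschetz fibration, possibly with
several critical points on one fibre. Its monodromy is a relation of the kind
below, in which $N_j$ is the number of critical points on the $j$-th singular
fibre. Over the sphere, the bound $\sum N_j\leq(4g+2)s$ was proved in \cite{bkp}.

\begin{theorem}\label{lefschetz}
Suppose that $2b-2+s>0$ and that
\[ [\alpha_1,\beta_1]\cdots[\alpha_b,\beta_b]\,\mu_1\cdots\mu_s=1 , \]
where all $\alpha_i,\beta_i,\mu_j$ lie in $H_g$ and $\mu_j$ is a positive
multitwist of length $N_j$. Then
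\[ N_1+\cdots+N_s\leq\frac{(g+1)(2g+1)}{g}\,(2b-2+s). \]
The constant is optimal for every $g$.
\end{theorem}

\begin{proof}
Optimality follows from Theorem \ref{sharp}. For the inequality we may assume
$s>0$. Put $N=\sum N_j$ and $n=2g+2$, and let $B$, $S$ and $e$ be as in Section
\ref{flat}. The relation defines a homomorphism $\pi_1(B\setminus S)\to H_g$. We
compose it with the Birman--Hilden homomorphism from $H_g$ to the mapping class
group of the sphere with $n$ unordered marked points (\cite{fm}, Section 9.4).

We first describe the image $\bar\mu_j$ of $\mu_j$. A multitwist determines the
isotopy classes of its curves and their multiplicities. Hence $\iota$ permutes
these classes and preserves the multiplicities. Represent them by geodesics for
an $\iota$-invariant hyperbolic metric. There are three cases for such a geodesic
$c$.
\begin{itemize}
\item If $\iota$ reflects $c$, then the twist about $c$ maps to a half twist
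exchanging two marked points. We regard this as the power $1/2$ of the twist
about a curve surrounding these two points.
\item If $\iota$ rotates $c$, then the twist about $c$ maps to the square of the
twist about the image of $c$.
\item If $\iota(c)\neq c$, then the product of the twists about $c$ and
$\iota(c)$ maps to the twist about their common image.
\end{itemize}
The resulting curves on the sphere are disjoint. Each has at least two marked
points on either side, since $c$ is homotopically non-trivial. So $\bar\mu_j$ is
a product of positive powers of twists about such curves, and the exponents add
up to at least $N_j/2$.

Pass to a connected cover $B'\to B$ of finite degree $d$, unramified outside $S$,
over which the marked points are no longer permuted. Let $S'$ be the preimage of
$S$. The Euler characteristic of $B'\setminus S'$ is $-de$. The monodromy now
takes values in the pure mapping class group, which is $\pi_1(M_{0,n})$. At each
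point of $S'$ it is a product $\prod t_c^{m_c}$ of twists about disjoint,
pairwise non-isotopic curves, with positive integer exponents. The sum of all
these exponents over $S'$ is at least $dN/2$.

Realise the monodromy by a continuous map to $M_{0,n}$, defined on the complement
of small discs around the points of $S'$. For one such point, pinch the curves
$c$ to obtain a point of $\Mbar$. Let $q_c$ be the local coordinates there that
smooth the nodes. The loop $q_c=\varepsilon w^{m_c}$, $|w|=1$, with the other
coordinates fixed, represents the conjugacy class of $\prod t_c^{m_c}$. After a
homotopy in a collar we can therefore extend our map over the disc by the same
formula.

We obtain a continuous map $u:B'\to\Mbar$ with
$u(B'\setminus S')\subset M_{0,n}$. Its local intersection numbers with the
boundary components are the $m_c$. Propositions \ref{keel} and \ref{psi} give
\[ \frac{2(n-2)}{n-1}\cdot\frac{dN}{2}\leq\sum_{i=1}^n\deg u^*\psi_i\leq n\,de . \]
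Hence $N\leq n(n-1)e/(n-2)$, as required.
\end{proof}

\begin{remark}
The case $s=1$ says that a non-separating Dehn twist in $H_g$ has stable
commutator length at least $g/\bigl(2(g+1)(2g+1)\bigr)$. This agrees with the
upper bound of Calegari, Monden and Sato \cite{cms}. In genus two, where $H_2$ is
the full mapping class group, the common value is $1/15$.
\end{remark}

\end{document}
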